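\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\df}{\mathrm{df}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\RSS}{\mathrm{RSS}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Degrees of freedom for non-convex least squares]{Degrees of freedom and risk for non-convex least squares estimation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic degrees of freedom and risk of the least squares estimator under a non-convex separable constraint, when the design is Gaussian and the number of predictors is proportional to the number of observations. The residual sum of squares converges to the value of an explicit variational problem of Parisi type. No convexity, smoothness or stability condition is needed. The limits of the degrees of freedom and the risk follow by differentiation, at all but countably many noise levels. The results cover $\ell_q$-balls with $q<1$, SCAD and MCP constraints, and discrete coefficients. For best subset selection they give the exact asymptotic cost of the model search. We show that this cost is a positive multiple of the number of predictors, so that Stein's risk estimate based on the divergence has a bias of the same order as the risk.
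\end{abstract}

\maketitle

\section{Introduction}

The effective degrees of freedom measure how much the training error of an estimator understates its prediction error, see \cite{Efron04}. For least squares over a convex set, the divergence of the fit estimates them without bias. \cite{HS14} showed that over a general closed set
\begin{equation}\label{eq:HS}
\df=\df_S+\int\psi\dd\nu .
\end{equation}
Here $\df_S$ is the expected divergence, $\psi$ is the density of the observation, and $\nu$ is a positive singular measure determined by the set. They identified the control of the last term as the main remaining difficulty. In particular, they asked what it amounts to for best subset selection, and what it implies for the risk.

For best subset selection the term is known as the search degrees of freedom. It was computed for orthogonal predictors by \cite{Tib15}, and represented by surface integrals for the penalized form by \cite{MH18}. For that form \cite{TR19} bounded it by $2.29p$, where $p$ is the number of predictors. It is a common explanation of why best subset selection can lose to the lasso in simulations, see \cite{HTT20}. These results do not give its size when the predictors interact.

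The standard model for exact comparisons of regression estimators has a Gaussian design and $p$ proportional to the sample size. In this model the risk is known for convex estimators \citep{BM12,TAH18}, for the Bayes estimator under the true prior \citep{RP19,BKMMZ19}, and for non-convex estimators that satisfy a stability condition \citep{Vil25}. All these answers are of the kind called replica symmetric. For model search, the non-rigorous replica method indicates that answers of this kind fail, see \cite{Sak16} and \cite{BMS19}. In this paper we solve the problem for general separable constraints, whether or not replica symmetry holds.

We now describe the setup. We observe
\[
Y=X\beta^*+\sigma Z\in\R^n,\qquad \sigma>0,
\]
where $Z$ is standard normal and $X$ is an independent $n\times p$ matrix with independent $\mathcal N(0,1/p)$ entries. We let $p\to\infty$ with $n/p\to\alpha\in(0,\infty)$. The coordinates of $\beta^*$ are deterministic and uniformly bounded, and their empirical distribution converges weakly to $\pi$.

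Let $B\subseteq\R$ be compact, and let $J:B\to[0,\infty)$ be bounded and lower semicontinuous with $J(\beta_0)=0$ for some $\beta_0\in B$. For $s>0$ put
\[
\Theta=\Big\{\beta\in B^p\;\Big|\;\sum_{j=1}^pJ(\beta_j)\le sp\Big\},\qquad K=X\Theta .
\]
We do not assume that $\beta^*\in\Theta$. Let $\hat\beta$ be any measurable global minimizer of $\|Y-X\beta\|^2$ over $\Theta$. Then $\pr(Y)=X\hat\beta$ is a metric projection onto $K$, and it estimates $\xi=X\beta^*$. We write
\[
\RSS=\|Y-\pr(Y)\|^2,\qquad \df=\frac1{\sigma^2}\sum_{i=1}^n\mathrm{cov}\big(Y_i,\pr_i(Y)\mid X\big).
\]
The function $J$ may be $1(\beta\ne0)$, $|\beta|^q$, or the SCAD or MCP penalty, and $B$ may be finite.

Our main result, Theorem \ref{thm:main} in Section \ref{sec:limit}, gives the limit of $\RSS/p$ and locates the estimation error. In Section \ref{sec:df} we derive the limits of the degrees of freedom and the risk. Section \ref{sec:bss} treats best subset selection with no bound on the coefficients. The proofs are in Section \ref{sec:proofs}, and Section \ref{sec:dis} relates them to the literature.

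\section{The limit of the least squares criterion}\label{sec:limit}

The limit is expressed through one-dimensional Gaussian integrals. Throughout, $G$ denotes a standard normal variable.

\begin{dfn}\label{dfn:R}
Let $\rho\ge0$. A \emph{profile} is a nondecreasing step function $m:[0,\rho)\to[0,\infty)$, say $m=m_i$ on $[x_i,x_{i+1})$ with $0=x_0<\dots<x_r=\rho$. For $x\in[0,\rho]$ put
\[
D(x)=1+\int_x^\rho m(y)\dd y,\qquad S(x)=\alpha\Big(\frac{\sigma^2}{D(0)^2}+\int_0^x\frac{\dd y}{D(y)^2}\Big),
\]
and let
\[
H=\frac12\Big(\frac{\sigma^2}{D(0)}+\int_0^\rho\frac{\dd y}{D(y)}\Big).
\]
For a Lipschitz function $f:\R\to\R$ define $f_r=f$ and
\[
f_i(h)=\frac1{m_i}\log E\exp\Big(m_if_{i+1}\big(h+\sqrt{S(x_{i+1})-S(x_i)}\,G\big)\Big),
\]
read as a plain expectation if $m_i=0$. We set $\cR_mf=Ef_0(\sqrt{S(0)}\,G)$.
\end{dfn}

The constraint enters through a scalar problem. For $\lambda\in\R$, $\theta\ge0$ and a true coefficient $t$, let
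\[
f^t(h)=\max_{\beta\in B}\Big\{h(\beta-t)-\frac\lambda2(\beta-t)^2-\theta J(\beta)\Big\}.
\]
Define
\begin{equation}\label{eq:P}
\cP(\rho,\lambda,\theta,m)=\alpha H+\frac12\int_0^\rho m(x)\dd\big(xS(x)\big)-\frac{\lambda\rho}2-\theta s-\int\cR_mf^t\,\pi(\mathrm dt)
\end{equation}
and
\[
V(\sigma,\rho)=\sup_{\lambda\in\R,\ \theta\ge0,\ m}\cP(\rho,\lambda,\theta,m),\qquad V(\sigma)=\inf_{\rho\ge0}V(\sigma,\rho).
\]
By partial integration, the first two terms in \eqref{eq:P} add up to
\begin{equation}\label{eq:simple}
\frac\alpha2\Big\{\sigma^2\Big(\frac2{D(0)}-\frac1{D(0)^2}\Big)+\int_0^\rho\Big(1+\frac1D-\frac1{D^2}\Big)\dd x\Big\}.
\end{equation}

\begin{theorem}\label{thm:main}
For every $\sigma>0$,
\[
\frac{\RSS}{2p}\to V(\sigma)\quad\text{in }L^1,
\]
and $V$ is nondecreasing. If $I\subseteq[0,\infty)$ is closed and $V(\sigma,\rho)>V(\sigma)$ for all $\rho\in I$, then $P(\|\hat\beta-\beta^*\|^2/p\in I)\to0$.
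\end{theorem}

In particular, if $V(\sigma,\cdot)$ has a unique minimizer $\rho^*$, then $\|\hat\beta-\beta^*\|^2/p\to\rho^*$ in probability. The prediction error for a new row of the design then tends to $\sigma^2+\rho^*$.

We outline the proof. We replace the minimum by a partition function. Under the associated Gibbs measure, the overlap of two independent draws is the normalized inner product of their error vectors. After a small perturbation, the joint law of all overlaps is determined by the law of a single one, and the profile $m$ is a multiple of its distribution function. One more observation then costs $H$, and the inner product of two residual vectors is the function $S$ of the overlap.

The decisive fact is that $H$ is a convex functional of the overlap, viewed as a random variable, with gradient proportional to $S$. This convexity comes from the squared error loss, and it holds for every $B$ and $J$. It gives a lower bound on $\RSS$ when the observations are added one at a time. It also means that adding the predictors one at a time gives a matching upper bound.

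The first example shows how the formula contains the one known from the convex theory.

\begin{ex}\label{ex:RS}
Fix $a\in(0,1)$. Let $m=(1/a-1)/\epsilon$ on $[\rho-\epsilon,\rho)$ and $m=0$ elsewhere, and let $\epsilon\to0$. By Laplace's method, the last step in Definition \ref{dfn:R} replaces $\lambda$ by $\tilde\lambda=\lambda-\alpha(1-a)$ in $f^t$. Call the resulting function $\tilde f^t$. With $\tau^2=\sigma^2+\rho$, the limit of $\cP$ is
\begin{equation}\label{eq:RS}
\alpha\tau^2\Big(a-\frac{a^2}2\Big)-\frac{\tilde\lambda\rho}2-\theta s-\int E\tilde f^t(\sqrt\alpha\,a\tau G)\,\pi(\mathrm dt).
\end{equation}
This is the replica symmetric expression. For ordinary least squares with $\alpha>1$, its supremum is $(\tau\sqrt\alpha-\sqrt\rho)^2/2$. The minimum over $\rho$ is $(\alpha-1)\sigma^2/2$, attained at $\rho=\sigma^2/(\alpha-1)$, as it should be.
\end{ex}

The second example shows that other profiles are needed without convexity.

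\begin{ex}
Let $B=\{-1,1\}$, $J=0$ and $\beta^*=0$, so that only $\rho=1$ is relevant. If $\alpha(1+\sigma^2)\le2/\pi$, where $\pi$ is the usual constant, then the supremum of \eqref{eq:RS} is $0$. For a constant profile $m$, on the other hand, \eqref{eq:simple} and the bound $Ee^{u|G|}\le2e^{u^2/2}$ give
\[
\cP(1,0,0,m)\ge\frac1m\Big(\frac\alpha2\log(1+m)-\log2-\sigma\sqrt\alpha\Big),
\]
which is positive for large $m$. Thus the replica symmetric formula predicts an asymptotically perfect fit, whereas $\RSS$ is of order $p$.
\end{ex}

\section{Degrees of freedom and risk}\label{sec:df}

The function $V$ determines both the degrees of freedom and the loss.

\begin{theorem}\label{thm:df}
The function $V(\sigma)-\alpha\sigma^2/2$ is concave, so $V$ is differentiable outside a countable set. If $V$ is differentiable at $\sigma$, then, in $L^1$,
\begin{equation}\label{eq:df}
\frac{\df}p\to\alpha-\frac{V'(\sigma)}\sigma,\qquad
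\frac{\|\xi-\pr(Y)\|^2}p\to2V(\sigma)+\alpha\sigma^2-2\sigma V'(\sigma).
\end{equation}
\end{theorem}

The risk given $X$, divided by $p$, has the same limit as the loss. Since $V'\ge0$, the limit of $\df/n$ is at most $1$. This is a property of the Gaussian design. For a fixed design, the degrees of freedom of a non-convex fit can exceed $n$ by any amount \citep{JFH15}.

Penalized estimators are covered as well. Write $V_s$ to show the dependence on the constraint. Since $\RSS$ is monotone in $s$, applying Theorem \ref{thm:main} on a finite grid of values of $s$ gives
\[
\frac1p\min_{\beta\in B^p}\Big\{\frac12\|Y-X\beta\|^2+\theta\sum_jJ(\beta_j)\Big\}\to\inf_{s>0}\{V_s(\sigma)+\theta s\}.
\]
The proof of Theorem \ref{thm:df} shows that the first limit in \eqref{eq:df} holds for the penalized fit, with $V$ replaced by this function.

\section{Best subset selection}\label{sec:bss}

In this section $K$ is the union of the subspaces spanned by $k$ columns of $X$. The divergence of $\pr$ equals $k$ almost everywhere, so the last term in \eqref{eq:HS} is $\df-k$. Let $V^{(\ell)}$ be the function $V$ for $B=[-\ell,\ell]$ and $J(\beta)=1(\beta\ne0)$.

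\begin{theorem}\label{thm:bss}
Let $\alpha>1$ and $k=\lfloor sp\rfloor$ with $0<s<1$. Put $V(\sigma)=\lim_{\ell\to\infty}V^{(\ell)}(\sigma)$. For best subset selection, $\RSS/(2p)\to V(\sigma)$ in $L^1$, and the conclusions of Theorem \ref{thm:df} hold. At every point where $V$ is differentiable,
\[
\frac{\df-k}p\to\alpha-s-\frac{V'(\sigma)}\sigma>0 .
\]
\end{theorem}

The risk estimate $\RSS-n\sigma^2+2\sigma^2k$, which is based on the divergence, is therefore too small by
\[
2\sigma^2\big(\alpha-s-V'(\sigma)/\sigma\big)p+o_P(p).
\]
The strict inequality in Theorem \ref{thm:bss} comes from a finite sample bound, which does not need a random design.

\begin{proposition}\label{prop:search}
Let $X$ be a fixed matrix of rank $p$ with singular values in $[1/C_0,C_0]$. Suppose that $|\beta^*_j|\le C_0$ for all $j$, and that $p/C_0\le k\le(1-1/C_0)p$. There are $c>0$ and $p_0$, depending only on $C_0$ and $\sigma$, such that $\df-k\ge cp$ for $p\ge p_0$.
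\end{proposition}

\section{Proofs}\label{sec:proofs}

We write $w=\beta-\beta^*$ and choose $L\ge1$ such that $|w_j|\le L$ for all $\beta\in B^p$. Put
\[
R(\beta,\beta')=\frac{w^Tw'}p,\qquad M(\beta)=\frac1p\sum_jJ(\beta_j).
\]
The residuals $g_a(\beta)=(Y-X\beta)_a$, which we call rows, are independent centered Gaussian processes with covariance $\sigma^2+R$. Letting $\lambda\to-\infty$ shows that $V(\sigma,\rho)=\infty$ for $\rho>L^2$, so we assume that $\rho\le L^2$. Constants $C$ depend only on the data of the problem.

Averages under a Gibbs measure are written $\av\cdot$. Independent draws $\beta^1,\beta^2,\dots$ from it are called replicas, and $R_{ll'}=R(\beta^l,\beta^{l'})$. We often use the standard consequence of Gaussian interpolation that if the covariance of a Gaussian term in the exponent changes by at most $\epsilon$, then the expected log partition function changes by at most $\epsilon$.

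\subsection{Discretization and the convexity inequality}
For small $\delta>0$ put
\[
b=\delta^{-1/10},\qquad\kappa=b^5 .
\]
Here $b$ is an inverse temperature and $\kappa$ is the strength of a penalty. We always let $p\to\infty$ first. We write $o_\delta(1)$ for quantities that do not depend on $p$ and tend to $0$ with $\delta$.

Minimizing $J$ on each cell of a grid gives a set $B_\delta\subseteq B$ with $\beta_0\in B_\delta$ and $|B_\delta|\le C/\delta$. Every $\beta\in B$ can be rounded to a point of $B_\delta$ within distance $\delta$ without increasing $J$. Let $f^t_b$ be defined as $f^t$, but with the maximum over $B$ replaced by $b^{-1}\log\sum_{B_\delta}\exp(b\,\cdot)$. For a profile $m<b$,
\begin{equation}\label{eq:soft}
-C\delta(b+|\lambda|)\le\cR_mf_b^t-\cR_mf^t\le b^{-1}\log|B_\delta| .
\end{equation}
To see this, note that $\cR_m$ is monotone and convex and commutes with adding constants. This gives the upper bound. For the lower bound, $f^t_b\ge f^t-\delta(|h|+L|\lambda|)$, and convexity gives
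\[
\cR_m(f^t-\delta|h|)\ge\cR_mf^t-\delta\big(\cR_m(f^t+|h|)-\cR_mf^t\big).
\]
The last bracket is at most $Cb$. Indeed, $f^t$ is $L$-Lipschitz, $S\le C$, and $\cR_mf$ lies between $Ef(h)$ and $b^{-1}\log Ee^{bf(h)}$ for $h\sim\mathcal N(0,S(\rho))$.

We identify a profile $m<b$ with the law $\zeta$ of a random variable $Q\in[0,\rho]$ by $P(Q\le x)=m(x)/b$ for $x<\rho$. Then
\begin{align}
D(x)&=1+bE\big(\rho-\max(x,Q)\big),\label{eq:D}\\
\int_0^\rho m\dd(xS)&=b\big(\rho S(\rho)-E\,QS(Q)\big).\label{eq:corr}
\end{align}
Through \eqref{eq:D}, the quantities $D$, $S$ and $H=H(\rho,Q)$ are defined for every law on $[0,\rho]$, and they depend continuously on that law. If $|\rho-\tilde\rho|\le\epsilon$ and $|Q-\tilde Q|\le\epsilon$, then \eqref{eq:D} also gives
\begin{equation}\label{eq:lip}
|H-\tilde H|+|S(x)-\tilde S(\tilde x)|\le Cb\epsilon\qquad\text{whenever }|x-\tilde x|\le\epsilon .
\end{equation}

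\begin{lemma}\label{lem:convex}
Let $Q$ and $Q'$ be random variables in $[0,\rho]$ with any joint law, and let $S$ be associated with $Q$. Then
\[
\alpha H(\rho,Q')\ge\alpha H(\rho,Q)+\frac b2E\big[(Q'-Q)S(Q)\big].
\]
\end{lemma}

\begin{proof}
Let $D_1$ be associated with $Q'$. Convexity of $1/y$ and of $y\mapsto\max(x,y)$ gives
\[
\frac1{D_1(x)}-\frac1{D(x)}\ge\frac{D(x)-D_1(x)}{D(x)^2}\ge\frac{bE[(Q'-Q)1(Q\ge x)]}{D(x)^2}.
\]
Integrate over $[0,\rho]$ and add $\sigma^2$ times the inequality at $x=0$.
\end{proof}

\subsection{Cascades and overlap arrays}
Let $\zeta$ have atoms $q_0<\dots<q_r=\rho$, and put $\zeta_i=\zeta([0,q_i])$. The Ruelle probability cascade with parameters $\zeta_0,\dots,\zeta_{r-1}$ is a random probability distribution $(v_\gamma)$ on the leaves $\gamma\in\mathbb N^r$ of a rooted tree. Put $Q(\gamma,\gamma')=q_i$ if the paths to $\gamma$ and $\gamma'$ separate at depth $i$.

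Give the vertices independent marks, identically distributed at each depth. Let $U(\gamma)=U_r(\omega_0,\dots,\omega_r)$ be a function of the marks on the path to $\gamma$, and assume that $e^U$ and $U$ are integrable given $\omega_0$. Define
\[
U_i=\zeta_i^{-1}\log E\big(e^{\zeta_iU_{i+1}}\mid\omega_0,\dots,\omega_i\big).
\]
We use three known facts. For the first and the third see Chapter 2 of \cite{Pan13}, in particular Theorems 2.9, 2.10, 2.13, 2.14, 2.16 and 2.17. For the second see \cite{PT07} or Chapter 14 of \cite{Tal11}.
\begin{itemize}
\item[(C1)] Given $\omega_0$, the variable $\log\sum_\gamma v_\gamma e^{U(\gamma)}$ has mean $U_0$, and its variance is bounded by a constant depending only on $\zeta$.
\item[(C2)] Draw $\gamma^1,\gamma^2$ with weights proportional to $v_\gamma e^{U(\gamma)}$, and average over all randomness. Then $Q(\gamma^1,\gamma^2)$ has law $\zeta$. Given that it equals $q_i$, the marks on the two paths agree up to depth $i$ and are conditionally independent afterwards. The root mark has its original law, and the mark at depth $j+1$ is drawn with density $e^{\zeta_j(U_{j+1}-U_j)}$ relative to its original law.
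\item[(C3)] Let $(R_{ll'})_{l,l'\ge1}$ be a random positive semidefinite array with constant diagonal $\rho$, whose law is invariant under permutations of the indices. Suppose that the Ghirlanda--Guerra identities
\[
d\,E\,FR_{1,d+1}^j=EF\,ER_{12}^j+\sum_{l=2}^dE\,FR_{1l}^j
\]
hold for all $d,j\ge1$ and all bounded functions $F$ of $(R_{ll'})_{l,l'\le d}$. Then $R_{12}\in[0,\rho]$. Moreover, the array is the limit in distribution of the arrays $Q(\gamma^l,\gamma^{l'})$, drawn from $(v_\gamma)$, for any sequence of laws $\zeta$ as above that converges to the law of $R_{12}$.
\end{itemize}

If $z(\gamma)$ is a centered Gaussian process with covariance $S(Q)$, built from independent increments along the tree, then (C1) says that
\begin{equation}\label{eq:casc}
b^{-1}E\log\sum_\gamma v_\gamma e^{bf(z(\gamma))}=\cR_mf .
\end{equation}
Independent terms in the exponent contribute additively. The next lemma computes the contribution of a row.

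\begin{lemma}\label{lem:row}
Let $g(\gamma)$ be centered Gaussian with covariance $\sigma^2+Q$. Then
\[
E\log\sum_\gamma v_\gamma e^{-bg(\gamma)^2/2}=-bH .
\]
Suppose that the cascade is tilted by one or more independent factors of this form. Then $g(\gamma^1)g(\gamma^2)$ has conditional mean $S(q_i)/\alpha$ given $Q(\gamma^1,\gamma^2)=q_i$, and $g(\gamma^1)^2$ has mean $S(\rho)/\alpha$. Different rows are independent given $Q(\gamma^1,\gamma^2)$.
\end{lemma}

\begin{proof}
Let $y_i$ be the sum of the increments of $g$ up to depth $i$. Put $D_i=D(q_i)$ and $\Delta_i=q_{i+1}-q_i$, so that $D_i=D_{i+1}+b\zeta_i\Delta_i$. Backward induction with a Gaussian integral gives
\[
U_i=-\frac{by_i^2}{2D_i}-\frac b2\int_{q_i}^\rho\frac{\dd x}{D(x)} .
\]
Since $y_0$ has variance $\sigma^2+q_0$ and $D=D(0)$ on $[0,q_0]$, the first claim follows.

Under the kernel in (C2), $y_{i+1}$ is Gaussian with mean $y_iD_{i+1}/D_i$ and variance $\Delta_iD_{i+1}/D_i$. Thus $y_i/D_i$ is a martingale that ends at $g$. Its increments have variance $\Delta_i/(D_iD_{i+1})=\int_{q_i}^{q_{i+1}}D^{-2}$, so $E(y_i/D_i)^2=S(q_i)/\alpha$. This gives the two means. For several rows the $U_i$ add, so the kernels factorize.
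\end{proof}

To enforce the identities in (C3) we use the usual perturbation. Let $\eta_j$, $j\ge1$, be independent centered Gaussian processes with covariances $(R/L^2)^j$. Put
\[
h_{-1}=p^{2/3}M(\beta),\qquad h_0=p^{2/3}R(\beta,\beta),\qquad h_j=p^{1/3}2^{-j}\eta_j(\beta).
\]
We add $\sum_{j\ge-1}x_jh_j$ to the exponent of the Gibbs weights, with $x_j\in[1,2]$. This changes the expected log partition function by $O(p^{2/3})$. Define
\[
\mathcal D=\sum_{j\ge-1}2^{-j}\min\big\{1,\ p^{-2/3}E\av{|h_j-E\av{h_j}|}\big\},
\]
where $\beta^*$ and $x$ are held fixed. We call a sequence of perturbed systems with $p\to\infty$ \emph{regular} if $\mathcal D\to0$.

\begin{lemma}\label{lem:GG}
Suppose that the log partition function has variance $O(p)$, uniformly in $\beta^*$ and in $x_j\in[0,3]$. Then the average of $\mathcal D$ over independent uniform $x_j\in[1,2]$ tends to $0$, uniformly in $\beta^*$.

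Every regular sequence has a subsequence along which $R_{11}$ and $M(\beta^1)$ converge in probability to constants, and $(R_{ll'})$ converges in distribution to an array as in \textup{(C3)}.
\end{lemma}

\begin{proof}
Let $\phi$ be the log partition function as a function of $x_j$. It is convex, $\phi'=\av{h_j}$, and $\phi''$ is the Gibbs variance of $h_j$. We have $|E\phi'|=O(p^{2/3})$, by Gaussian partial integration when $j\ge1$. Hence $\int_1^2E\phi''=O(p^{2/3})$. Comparing $\phi'$ with difference quotients of step $y\le1$ gives
\[
\int_1^2E|\phi'-E\phi'|=O(yp^{2/3}+p^{1/2}/y),
\]
which is $O(p^{7/12})$ for $y=p^{-1/12}$. This proves the first claim.

Along a regular sequence, $R_{11}$ and $M$ concentrate, and
\[
E\av{Fh_j(\beta^1)}-E\av FE\av{h_j}=o(p^{2/3})
\]
for every bounded $F$. For $j\ge1$, partial integration turns the left hand side into $p^{2/3}x_j(4L^2)^{-j}$ times
\[
E\Big\langle F\Big(\sum_{l=1}^dR_{1l}^j-dR_{1,d+1}^j\Big)\Big\rangle-E\av FE\av{R_{11}^j-R_{12}^j}.
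\]
The terms with $R_{11}$ cancel in the limit, and the identities remain.
\end{proof}

In all the systems below the number of rows is Poisson with mean $O(p)$, and the variance condition holds. To see this, apply the Efron--Stein inequality to three independent groups of variables.

The first group consists of the rows. Adding a row $g$ changes the log partition function by at most $b\av{g^2}/2$ in absolute value, so the Poisson Poincar\'e inequality gives $O(p)$. The second group consists of the $\eta_j$ and the Gaussian marks at the root of the cascade, if there is one. The Gaussian Poincar\'e inequality gives $O(p)$. The rest of the cascade contributes $O(1)$ by (C1).

The last tool lets us carry out limiting computations on cascades.

\begin{lemma}\label{lem:cont}
Consider a sequence of random probability measures with random functions $A>0$. Suppose that the values $(A^l)_{l\ge1}$ at replicas converge in distribution, and that $E\av{A^2+\log^2A}$ is bounded. Then $E\log\av A$ has a limit that depends only on the limit law.

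Suppose in addition that $A\le1$, that $F$ is a random function of two replicas whose values converge jointly with $(A^l)$, and that $E\av{F^2}$ and $E[\av{F^2A^1A^2}/\av A^2]$ are bounded. Then the same conclusion holds for $E[\av{FA^1A^2}/\av A^2]$.
\end{lemma}

\begin{proof}
Empirical averages over many replicas approximate $\av A$ and $\av{FA^1A^2}$ in $L^2$, uniformly along the sequence. Hence these variables converge jointly in distribution, to a law determined by the limit law. The bounds $\av{\log A}\le\log\av A\le\av A$ show that $\av A$ is tight in $(0,\infty)$ and that $\log\av A$ is bounded in $L^2$. The ratio is bounded in $L^2$ by Jensen's inequality.
\end{proof}

We apply the second part with $A=e^{-bW/2}$, where $W$ is a sum of squares of new rows, and with $F$ of polynomial growth in these rows. The moment conditions then follow from Chebyshev's association inequality $\av{W^je^{-bW/2}}\le\av{W^j}\av{e^{-bW/2}}$.

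\subsection{The lower bound}
Let $N$ be Poisson with mean $\alpha p$. Adding a row increases each of the minima considered below by at most $g(\beta)^2/2$, where $\beta$ is the previous minimizer. Therefore using $N$ rows instead of $n$ changes their expectations by $o(p)$. With $n$ rows their variances are $O(p)$, by the Efron--Stein inequality.

\begin{lemma}\label{lem:lower}
Fix $\rho,\lambda,\theta$ and $m$, and let the rows have any noise level $\sigma'\ge\sigma$. Then
\[
\liminf_p\frac1pE\min_{\beta\in B_\delta^p}\Big\{\frac12\sum_{a\le N}g_a^2+\theta p(M-s)+\kappa p\big(R(\beta,\beta)-\rho\big)^2\Big\}\ge\cP-o_\delta(1),
\]
where $\cP=\cP(\rho,\lambda,\theta,m)$ is computed with $\sigma$.
\end{lemma}

\begin{proof}
Take $\delta$ so small that $m<b$, and consider the cascade associated with $m$. Let $z_j(\gamma)$ be independent with covariance $S(Q)$. For $u\in[0,1]$ let $N_u$ be Poisson with mean $u\alpha p$, and put
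\begin{multline*}
\cE_u(\beta,\gamma)=\frac12\sum_{a\le N_u}g_a^2+\theta p(M-s)-\sqrt{1-u}\sum_jw_jz_j(\gamma)\\
+u\kappa p\big(R(\beta,\beta)-\rho\big)^2+(1-u)\frac{\lambda p}2\big(R(\beta,\beta)-\rho\big).
\end{multline*}
Let $\phi(u)$ be $(bp)^{-1}$ times the expected log partition function of the perturbed weights $v_\gamma e^{-b\cE_u}$, averaged over $x$. The normalized expected minimum in the lemma is at least $-\phi(1)-o(1)$.

At $u=0$ the coordinates decouple. Since $t\mapsto\cR_mf^t$ is continuous, \eqref{eq:casc} and \eqref{eq:soft} give
\[
\limsup_p\phi(0)\le\int\cR_mf^t\,\pi(\mathrm dt)+\frac{\lambda\rho}2+\theta s+o_\delta(1).
\]
For $0<u<1$, the derivative $\phi'(u)$ is the average over $x$ of
\begin{multline*}
\frac\alpha bE\log\av{e^{-bg^2/2}}-\frac b2E\av{S(\rho)R_{11}-S(Q_{12})R_{12}}\\
+E\Big\langle\frac\lambda2(R_{11}-\rho)-\kappa(R_{11}-\rho)^2\Big\rangle,
\end{multline*}
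where $g$ is a new row and $Q_{12}=Q(\gamma^1,\gamma^2)$. This expression is bounded uniformly in $p$, $u$ and $x$. By Lemma \ref{lem:GG} and Fatou's lemma, it is enough to bound it for fixed $u$ along regular sequences.

Pass to a subsequence as in Lemma \ref{lem:GG}, with $R_{11}\to\rho'$ and $(R_{12},Q_{12})\to(Q',Q)$ in distribution. By (C2), $Q$ has the law $\zeta$ associated with $m$. By (C3) and Lemmas \ref{lem:row} and \ref{lem:cont}, the first term tends to $-\alpha H(\rho',Q')$, with $H$ computed at noise level $\sigma'$. Replacing $\sigma'$ by $\sigma$ can only increase this.

Next replace $(\rho',Q')$ by $(\rho,\min(Q',\rho))$ in the first two terms. By \eqref{eq:lip}, the resulting error and the last term add up to at most
\[
(Cb+|\lambda|)|\rho'-\rho|-\kappa(\rho'-\rho)^2\le\frac{(Cb+|\lambda|)^2}{4\kappa}=o_\delta(1).
\]
By Lemma \ref{lem:convex} and \eqref{eq:corr}, the first two terms are now at most
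\[
-\alpha H(\rho,Q)-\frac b2\big(\rho S(\rho)-E\,QS(Q)\big)=-\alpha H-\frac12\int_0^\rho m\dd(xS).
\]
Integration over $u$ gives $\limsup_p\phi(1)\le-\cP+o_\delta(1)$.
\end{proof}

\subsection{The upper bound}
In this part we let the $\beta_j^*$ be independent with law $\pi$. This is no restriction. The quantity $E\,\RSS/p$ is invariant under permutations of $\beta^*$, and it changes by at most $C\|\beta^*-\tilde\beta^*\|/\sqrt p$ when $\beta^*$ is replaced by $\tilde\beta^*$. Hence the deterministic and the random case have the same limiting behaviour.

\begin{lemma}\label{lem:upper}
Fix $\rho$, and let
\[
\cE_p(\beta)=\frac12\sum_{a\le N}g_a^2+\kappa p\big\{(R(\beta,\beta)-\rho)^2+(M-s)_+^2\big\}.
\]
Then $\limsup_pp^{-1}E\min_{B_\delta^p}\cE_p\le V(\sigma,\rho)+o_\delta(1)$.
\end{lemma}

\begin{proof}
Let $\phi_p$ be the expected log partition function of the perturbed weights $e^{-b\cE_p}$. We prove that, after averaging over $x$ and $\beta^*$,
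\begin{equation}\label{eq:incr}
\liminf_pb^{-1}(\phi_{p+1}-\phi_p)\ge-V(\sigma,\rho)-o_\delta(1).
\end{equation}
This suffices, since the unperturbed log partition function is at most $-b\min\cE_p+p\log|B_\delta|$.

\emph{A common base system.} Let the $W_{aj}$ be independent standard normal, and put
\[
u_a(\beta)=\sigma Z_a-\frac1{\sqrt{p+1}}\sum_{j\le p}W_{aj}w_j,\qquad
T_{ll'}=\frac1{p+1}\sum_{a\le N}u_a(\beta^l)u_a(\beta^{l'}).
\]
Let $\av\cdot$ refer to the perturbed system with $p$ coordinates in which the $u_a$ replace the $g_a$.

The rows of the system of size $p$ can be written as $u_a-e_a/\sqrt{p+1}$, where the $e_a$ are independent with covariance $R$. The system of size $p+1$ has the rows $u_a-W_{a,p+1}w_{p+1}/\sqrt{p+1}$, together with a Poisson$(\alpha)$ number of new rows. Its perturbation can be replaced by that of the smaller system, because the means and covariances differ by $O(p^{-1/3})$. Thus
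\[
\phi_{p+1}-\phi_p=E\log\av{A_+}-E\log\av{A_-}+o(1),
\]
where
\begin{align*}
A_-&=\exp b\Big\{y-\frac{\sum_ae_a^2}{2(p+1)}\Big\},\\
A_+&=\sum_{\beta_{p+1}\in B_\delta}\exp b\Big\{w_{p+1}z-\frac{w_{p+1}^2\sum_aW_{a,p+1}^2}{2(p+1)}-\frac12\sum_{\text{new}}g_a^2-\kappa\Gamma\Big\}.
\end{align*}
Given the base system, $z$ and $y$ are centered Gaussian with covariances $T_{ll'}$ and $T_{ll'}R_{ll'}$. The change in the penalty is, up to $O(1/p)$,
\begin{multline*}
\Gamma=(R_{11}-\rho)^2+2(R_{11}-\rho)(w_{p+1}^2-R_{11})\\
+(M-s)_+^2+2(M-s)_+\big(J(\beta_{p+1})-M\big).
\end{multline*}

We have $T_{11}\le C(\|W\|_{\mathrm{op}}^2+\|Z\|^2)/p$, and every exponential moment of this bound stays bounded as $p\to\infty$. Hence $A_+$ and $A_-$ satisfy the moment condition of Lemma \ref{lem:cont}, and the increments are uniformly bounded. By Lemma \ref{lem:GG}, it is enough to prove \eqref{eq:incr} along a regular sequence of base systems, with $x$ and $\beta_1^*,\dots,\beta^*_p$ fixed and with only $\beta^*_{p+1}$ averaged.

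Pass to a subsequence with $R_{11}\to\rho'$, $M\to s'$ and $R_{12}\to Q'$ in distribution. Let $S_*$ be the function $S$ associated with $(\rho',Q')$, extended continuously to $\R$ by constants. Choose profiles $m^{(i)}<b$ on $[0,\rho')$ whose laws converge to that of $Q'$. The associated functions $S$ converge uniformly to $S_*$.

\emph{The residual overlaps.} We claim that
\begin{equation}\label{eq:T}
E\av{(T_{12}-S_*(R_{12}))^2}\to0,\qquad E\av{(T_{11}-S_*(\rho'))^2}\to0 .
\end{equation}
By the Mecke formula, a sum over the Poisson rows can be replaced by the addition of new rows. Let $\av\cdot_1$ and $\av\cdot_2$ denote the base system tilted by one and by two new rows, and let superscripts indicate replicas. Up to $o(1)$, the first expression in \eqref{eq:T} equals
\[
\alpha^2E\av{u_1^1u_1^2u_2^1u_2^2}_2-2\alpha E\av{S_*(R_{12})u_1^1u_1^2}_1+E\av{S_*(R_{12})^2}.
\]
The terms in $T_{12}^2$ that involve the same row twice contribute only $O(1/p)$. By (C3) and Lemma \ref{lem:cont}, the limit can be computed on the cascades for $m^{(i)}$. By Lemma \ref{lem:row} and (C2), it is $(1-2+1)ES_*(Q')^2=0$. The second claim follows in the same way from one replica.

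\emph{The limit of the increment.} Put
\[
\epsilon=\rho'-\rho,\qquad\epsilon'=(s'-s)_+,\qquad\lambda=\alpha+4\kappa\epsilon,\qquad\theta=2\kappa\epsilon'.
\]
At replicas, $\sum_aW_{a,p+1}^2/p\to\alpha$ and $\sum_ae_a^2/p\to\alpha\rho'$ in probability. By \eqref{eq:T}, the values of $A_\pm$ at replicas therefore have the same limit law as on the cascades for $m^{(i)}$, when $z$, $y$ and the new rows are independent with covariances $S(Q)$, $QS(Q)$ and $\sigma^2+Q$.

On a cascade, (C1) gives $b^{-1}E\log\sum v_\gamma e^{by(\gamma)}=\frac12\int m\dd(xS)$. Lemmas \ref{lem:row} and \ref{lem:cont} and \eqref{eq:casc} now show that $b^{-1}(\phi_{p+1}-\phi_p)$ converges to the limit as $i\to\infty$ of
\begin{equation}\label{eq:cav}
\Big[\int\cR_mf_b^t\,\pi(\mathrm dt)-\alpha H-\frac12\int_0^{\rho'}m\dd(xS)\Big]_{m=m^{(i)}}
+\frac{\lambda\rho'}2-\kappa\epsilon^2+\theta s'-\kappa\epsilon'^2 .
\end{equation}
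The terms outside the bracket equal
\[
\frac{\lambda\rho}2+\theta s+\frac{\alpha\epsilon}2+\kappa\epsilon^2+\kappa\epsilon'^2 .
\]

It remains to move from $\rho'$ to $\rho$. If $\rho\le\rho'$, replace $Q$ by $\min(Q,\rho)$. Otherwise move the top atom of $Q$ from $\rho'$ to $\rho$. This gives a profile $\tilde m<b$ on $[0,\rho)$ that can be realized on the same cascade. By \eqref{eq:corr}, \eqref{eq:lip} and Gaussian interpolation in \eqref{eq:casc}, the bracket changes by at most $Cb^2|\epsilon|$, whatever the values of $\lambda$ and $\theta$. Since $|\lambda|\le C\kappa$, \eqref{eq:soft} shows that \eqref{eq:cav} is at least
\[
-\cP(\rho,\lambda,\theta,\tilde m)-C\delta\kappa-Cb^2|\epsilon|+\kappa\epsilon^2\ge-V(\sigma,\rho)-C\delta\kappa-Cb^4/\kappa .
\]
Both error terms are $o_\delta(1)$, and \eqref{eq:incr} follows.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
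Let $V(\sigma,\rho)<\infty$, and let $\beta$ minimize $\cE_p$. Lemma \ref{lem:upper} gives $E(M-s)_+^2=O(1/\kappa)$. Replace by $\beta_0$ the $\lceil p(M-s)_+/s\rceil$ coordinates with the largest values of $J$, or all coordinates if that number exceeds $p$. The result belongs to $\Theta$. The norm of the residual divided by $\sqrt p$ changes by at most $C\|X\|_{\mathrm{op}}((M-s)_++1/p)^{1/2}$. Letting $p\to\infty$ and then $\delta\to0$ gives
\[
\limsup_pE\,\RSS/(2p)\le V(\sigma).
\]

For the other direction fix $\rho$ and $v<V(\sigma,\rho)$, and choose parameters with $\cP>v$. Suppose that $\beta\in\Theta$ and $|R(\beta,\beta)-\rho|\le\delta$. Its rounding to $B_\delta^p$ has $\theta(M-s)\le0$ and $\kappa(R-\rho)^2\le C\kappa\delta^2$. With probability tending to one, rounding changes $\|Y-X\beta\|^2/p$ by at most $C\delta$, uniformly in $\beta$. By Lemma \ref{lem:lower} and concentration of the minimum, there is thus a $\delta>0$ such that, with probability tending to one, $\|Y-X\beta\|^2/(2p)>v$ for all such $\beta$.

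Finitely many of these neighbourhoods cover $[0,L^2]$. Hence for every $v<V(\sigma)$ we have $\RSS/(2p)>v$ with probability tending to one. Together with the upper bound, this gives convergence in $L^1$.

The lower bound holds at every noise level $\sigma'\ge\sigma$, so $V(\sigma')\ge V(\sigma)$. For the last claim, cover $I\cap[0,L^2]$ in the same way, choosing $v>V(\sigma)$ at each point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:df}]
For fixed $X$ and $Z$,
\[
\frac{\RSS}2-\frac{\sigma^2\|Z\|^2}2=\min_{\beta\in\Theta}\Big\{\frac12\|Xw\|^2-\sigma Z^TXw\Big\}
\]
is concave in $\sigma$, and $-Z^TX\hat w$ is a supergradient, where $\hat w=\hat\beta-\beta^*$. Divided by $p$, these concave functions converge in probability to $V(\sigma)-\alpha\sigma^2/2$. At a point of differentiability, comparison with difference quotients gives $Z^TX\hat w/p\to\alpha\sigma-V'(\sigma)$ in probability.

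For any fixed $\beta\in\Theta$ we have $\|X\hat w\|\le2\sigma\|Z\|+\|Xw\|$, so the convergence also holds in $L^1$. Finally,
\[
\df=\sigma^{-1}E(Z^TX\hat w\mid X),\qquad\|X\hat w\|^2=\RSS-\sigma^2\|Z\|^2+2\sigma Z^TX\hat w .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:search}]
Here constants depend on $C_0$ and $\sigma$. By restricting to the column space we may assume that $n=p$. Let $X_j$ be the columns of $X$, and let $a_j$ be the dual basis, so that $a_j^T\pr(y)=\hat\beta_j(y)$.

The derivative of $\pr$ is a positive semidefinite matrix measure, and $\nu$ is the trace of its singular part $\boldsymbol\nu$, see Lemma 1 and the proof of Theorem 2 in \cite{HS14}. Since $\sum_ja_ja_j^T\le CI$,
\[
\df-k\ge c\sum_j\int\psi\dd(a_j^T\boldsymbol\nu a_j).
\]
The function $t\mapsto\hat\beta_j(y+ta_j)$ is nondecreasing and piecewise linear. By Fubini's theorem, the $j$th integral is the expected sum of its jumps on the line through $Y$, each weighted by the conditional Gaussian density of $t$ on that line. We show that there is a jump of size at least $c$, at a bounded distance from the conditional mean, for a positive fraction of the $j$.

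First, the nonzero coefficients stay away from zero. Let $u=y-\pr(y)\ne0$. Then exactly $k$ coefficients are nonzero, and $X_j^Tu=0$ for each of them. Some inactive $i$ has $|X_i^Tu|\ge c\|u\|/\sqrt p$. Exchanging an active $j$ for $i$ cannot improve the fit, so
\[
|X_i^T(u+\hat\beta_jX_j)|\le|\hat\beta_j|\,\|X_i\|\,\|X_j\|.
\]
Hence
\begin{equation}\label{eq:gap}
|\hat\beta_j(y)|\ge c\,\mathrm{dist}(y,K)/\sqrt p\qquad\text{whenever }\hat\beta_j(y)\ne0 .
\end{equation}

The coordinates of $X^{-1}Y$ are Gaussian with variance at least $c$. By Markov's inequality, there is an event of probability at least $1/2$ on which $\|Z\|^2\le Cp$ and fewer than $(p-k)/2$ of these coordinates are smaller than $c$ in absolute value. On this event $\mathrm{dist}(Y,K)\ge c\sqrt p$, and the smallest nonzero $|\hat\beta_i|$ is at most $C$. Moreover, at least half of the indices $j$ satisfy
\[
|\hat\beta_j|+|X_j^Tu|+|a_j^TZ|\le C .
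\]

Fix such a $j$. Set the $j$th coefficient to $1$ or $-1$, and delete the smallest active coefficient if $j$ was inactive. This increases $\|Y-X\beta\|^2/2$ by at most a constant $C_1$. Replacing $Y$ by $Y+ta_j$ adds $-t\beta_j$ to the criterion, up to a term that does not depend on $\beta$. Thus every minimizer has $\beta_j>0$ for $t>C_1$, and $\beta_j<0$ for $t<-C_1$.

For large $p$, the distance from $K$ stays above $c\sqrt p$ when $|t|\le C_1+1$. By \eqref{eq:gap}, $\hat\beta_j$ then has a jump of size at least $c$ in $[-C_1,C_1]$. Since $|a_j^TZ|\le C$, the conditional density at the jump is at least $c$. Summation over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bss}]
Let $\RSS^{(\ell)}$ refer to $B=[-\ell,\ell]$. Since $\RSS\le\RSS^{(\ell)}$, only a lower bound is needed. With probability tending to one, the singular values of $X$ lie in $[1/C,C]$ and $\|Y\|^2\le Cp$. Then $\|\hat\beta\|^2\le C_2p$, and at most $\epsilon p$ coefficients exceed $\ell$ in absolute value, where $\epsilon=C_2/\ell^2$. Constants do not depend on $\ell$.

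Consider a set $\cA$ with $|\cA|\le\epsilon p$ and a vector $v\in\R^{\cA}$ with $\|v\|^2\le C_2p$. Let $\Lambda(\cA,v)$ be the minimum of $\|Y-X_{\cA}v-X\beta\|^2$ over those $\beta\in[-\ell,\ell]^p$ that vanish on $\cA$, have at most $k$ nonzero coordinates, and satisfy $\|\beta\|^2\le C_2p$. On the event above, $\RSS\ge\Lambda(\cA,v)$ for one such pair.

For a fixed pair, $\sigma Z+X_{\cA}(\beta^*_{\cA}-v)$ is Gaussian noise of a level $\sigma'\in[\sigma,C]$, independent of the other columns. Setting $\beta^*_{\cA}$ to zero changes $E\,\RSS^{(\ell)}$ by at most $C\sqrt\epsilon\,p$. The convergence of $E\,\RSS^{(\ell)}/p$ is uniform on $[\sigma,C]$, since these functions of the noise level are uniformly Lipschitz. As $V^{(\ell)}$ is nondecreasing, we get
\[
E\Lambda(\cA,v)/p\ge2V^{(\ell)}(\sigma)-C\sqrt\epsilon-o(1),
\]
uniformly in $\cA$ and $v$.

The variable $\sqrt{\Lambda(\cA,v)}$ is a $C$-Lipschitz function of the standard normal entries of $\sqrt pX$ and $Z$. Hence $\Lambda(\cA,v)$ falls below its mean by $\epsilon^{1/4}p$ with probability at most $2e^{-c\sqrt\epsilon\,p}$. The sets $\cA$, each with a $\sqrt{\epsilon p}$-net of vectors $v$, give at most $e^{C\epsilon\log(1/\epsilon)p}$ pairs. Moving $v$ to the net changes $\Lambda$ by at most $C\sqrt\epsilon\,p$. For large $\ell$, a union bound therefore gives
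\[
\RSS/p\ge2V^{(\ell)}(\sigma)-C\epsilon^{1/4}
\]
with probability tending to one.

Letting $\ell\to\infty$ proves convergence in probability, and $\RSS\le\|Y\|^2$ gives convergence in $L^1$. The proof of Theorem \ref{thm:df} applies unchanged. The limit of $(\df-k)/p$ is positive by Proposition \ref{prop:search}.
\end{proof}

\section{Discussion}\label{sec:dis}

Theorems \ref{thm:main} and \ref{thm:df} extend the exact asymptotic theory of least squares from convex to general separable constraints. For best subset selection, Theorem \ref{thm:bss} evaluates the singular term in \eqref{eq:HS} to leading order and shows that it cannot be neglected. The same function $V$ gives the risk, so model search and convex regularization can be compared in one model.

The proof draws on the theory of mean field spin glasses. The interpolation with a cascade is due to \cite{Gue03}, and the addition of one coordinate is due to \cite{ASS03}. Their combination with ultrametricity follows Panchenko's proof of the Parisi formula, see \cite{Pan13}. That formula was first proved by \cite{Tal06}, and its zero temperature form by \cite{AC17}. Interpolation by adding constraints one at a time goes back to \cite{FL03}, and $H$ is a functional of the type introduced by \cite{CS92}.

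The Parisi formula does not apply directly, since the least squares criterion is not a Gaussian process in $\beta$. Writing it as a maximum over a dual vector gives a bipartite interaction. For such interactions the general results of \cite{Mou21} and \cite{CM25} give one-sided bounds and critical point representations. What closes the gap here is Lemma \ref{lem:convex}. It holds for every coupling of the two overlaps, so no synchronization between them is needed.

Formulas with broken replica symmetry for regularized least squares were predicted by \cite{BMS19}, and \cite{Sto23} proposed related formulas by a lifted duality method. We have not compared these term by term with \eqref{eq:P}. Binary coefficients correspond to perceptron and Hopfield type models, which have a large literature of their own, and we claim no priority for the free energy in that special case.

The results have clear limits. The design is Gaussian with independent entries. The coefficients are bounded, except for best subset selection with $\alpha>1$. We have not determined whether $V$ has points of non-differentiability for a given problem, and at such points the limits in \eqref{eq:df} are not established. The formula depends on $\pi$, so it describes the bias of the divergence but does not estimate it from data. Finally, it concerns the global minimizer. Whether an efficient algorithm can reach the value $V(\sigma)$, and what degrees of freedom algorithms such as forward selection have, are questions that we leave open.

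\begin{thebibliography}{99}

\bibitem[Aizenman et al.(2003)]{ASS03} Aizenman, M., Sims, R. and Starr, S. L. (2003). Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68, 214403.

\bibitem[Auffinger and Chen(2017)]{AC17} Auffinger, A. and Chen, W.-K. (2017). Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45.

\bibitem[Barbier et al.(2019)]{BKMMZ19} Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborov\'a, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci. USA} 116.

\bibitem[Bayati and Montanari(2012)]{BM12} Bayati, M. and Montanari, A. (2012). The LASSO risk for Gaussian matrices. \emph{IEEE Trans. Inform. Theory} 58.

\bibitem[Bereyhi et al.(2019)]{BMS19} Bereyhi, A., M\"uller, R. R. and Schulz-Baldes, H. (2019). Statistical mechanics of MAP estimation: general replica ansatz. \emph{IEEE Trans. Inform. Theory} 65.

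\bibitem[Chen and Mourrat(2025)]{CM25} Chen, H.-B. and Mourrat, J.-C. (2025). On the free energy of vector spin glasses with non-convex interactions. \emph{Probab. Math. Phys.} 6.

\bibitem[Crisanti and Sommers(1992)]{CS92} Crisanti, A. and Sommers, H.-J. (1992). The spherical $p$-spin interaction spin glass model: the statics. \emph{Z. Phys. B} 87.

\bibitem[Efron(2004)]{Efron04} Efron, B. (2004). The estimation of prediction error: covariance penalties and cross-validation. \emph{J. Amer. Statist. Assoc.} 99.

\bibitem[Franz and Leone(2003)]{FL03} Franz, S. and Leone, M. (2003). Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111.

\bibitem[Guerra(2003)]{Gue03} Guerra, F. (2003). Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233.

\bibitem[Hansen and Sokol(2014)]{HS14} Hansen, N. R. and Sokol, A. (2014). Degrees of freedom for nonlinear least squares estimation. arXiv:1402.2997.

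\bibitem[Hastie et al.(2020)]{HTT20} Hastie, T., Tibshirani, R. and Tibshirani, R. J. (2020). Best subset, forward stepwise or lasso? Analysis and recommendations based on extensive comparisons. \emph{Statist. Sci.} 35.

\bibitem[Janson et al.(2015)]{JFH15} Janson, L., Fithian, W. and Hastie, T. (2015). Effective degrees of freedom: a flawed metaphor. \emph{Biometrika} 102.

\bibitem[Mikkelsen and Hansen(2018)]{MH18} Mikkelsen, F. R. and Hansen, N. R. (2018). Degrees of freedom for piecewise Lipschitz estimators. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54.

\bibitem[Mourrat(2021)]{Mou21} Mourrat, J.-C. (2021). Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2.

\bibitem[Panchenko(2013)]{Pan13} Panchenko, D. (2013). \emph{The Sherrington--Kirkpatrick Model}. Springer.

\bibitem[Panchenko and Talagrand(2007)]{PT07} Panchenko, D. and Talagrand, M. (2007). Guerra's interpolation using Derrida--Ruelle cascades. arXiv:0708.3641.

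\bibitem[Reeves and Pfister(2019)]{RP19} Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory} 65.

\bibitem[Sakata(2016)]{Sak16} Sakata, A. (2016). Evaluation of generalized degrees of freedom for sparse estimation by replica method. \emph{J. Stat. Mech.}, 123302.

\bibitem[Stojnic(2023)]{Sto23} Stojnic, M. (2023). Fully lifted random duality theory. Preprint.

\bibitem[Talagrand(2006)]{Tal06} Talagrand, M. (2006). The Parisi formula. \emph{Ann. of Math.} 163.

\bibitem[Talagrand(2011)]{Tal11} Talagrand, M. (2011). \emph{Mean Field Models for Spin Glasses, Volume II}. Springer.

\bibitem[Thrampoulidis et al.(2018)]{TAH18} Thrampoulidis, C., Abbasi, E. and Hassibi, B. (2018). Precise error analysis of regularized M-estimators in high dimensions. \emph{IEEE Trans. Inform. Theory} 64.

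\bibitem[Tibshirani(2015)]{Tib15} Tibshirani, R. J. (2015). Degrees of freedom and model search. \emph{Statist. Sinica} 25.

\bibitem[Tibshirani and Rosset(2019)]{TR19} Tibshirani, R. J. and Rosset, S. (2019). Excess optimism: how biased is the apparent error of an estimator tuned by SURE? \emph{J. Amer. Statist. Assoc.} 114.

\bibitem[Vilucchio et al.(2025)]{Vil25} Vilucchio, M. et al. (2025). Asymptotics of non-convex generalized linear models in high dimensions: a proof of the replica formula. Preprint.

\end{thebibliography}

\end{document}
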